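\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbf R}
\newcommand{\Sym}{\operatorname{Sym}^2}
\newcommand{\G}{\Gamma}
\newcommand{\Gb}{\overline\Gamma}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\head}[1]{\bigskip\centerline{\large #1}\nopagebreak\medskip}

\begin{document}

\begin{center}
{\Large HYPERBOLIC POLYNOMIALS AND\\[4pt] THE DIRICHLET PROBLEM WITH $L^p$ DATA}
\end{center}
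\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\centerline{\bf ABSTRACT}
\begin{quote}
Let $M$ be a Dirichlet--G\aa rding polynomial on $\Sym(\R^n)$. The operator $M(D^2u)$ extends continuously, as a measure, to non-smooth subsolutions exactly when $M$ is of divergence type. For every such $M$ which involves all the variables, we determine the exponents $p\ge1$ for which the Dirichlet problem for $M(D^2u)=f$ has a continuous solution whenever $0\le f\in L^p$. The necessary and sufficient condition is
$$\dim W<2p\,\rk W\qquad\text{for all subspaces }\{0\}\ne W\subset\R^n,$$
where $\rk W$ is the G\aa rding rank of the projection onto $W$. The same condition is equivalent to the Alexandrov maximum principle in $L^p$. No invariance of $M$ is assumed. The thresholds of Alexandrov, Trudinger, Ko\l odziej, Dinew--Ko\l odziej and Sroka are special cases, and all follow from one real-variable argument, an iterated monotonicity formula.

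As an application, a linear elliptic operator whose measurable coefficients take at most $n/2$ values satisfies the maximum principle in $L^q$ for every $q>n/2$, whatever its ellipticity ratio.
\end{quote}

\bigskip
\centerline{\bf TABLE OF CONTENTS}
\begin{quote}
1. Introduction.\\
2. Polynomials of Divergence Type.\\
3. The Volume of Sublevel Sets.\\
4. The Dirichlet Problem.\\
5. Necessity of the Rank Condition.\\
6. Examples and Further Operators.\\
Appendix A. The Operator as a Measure.\\
Appendix B. H\"older Continuity.
\end{quote}

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{eq}
M(D^2u)=f,
\end{equation}
where $M$ is a hyperbolic polynomial and $f\ge0$ is only assumed to lie in $L^p$.

A real homogeneous polynomial $M$ of degree $m\ge 1$ on the space $\Sym(\R^n)$ of symmetric matrices is a {\sl Dirichlet--G\aa rding polynomial} if, whenever $A$ is positive definite, $M(A)>0$ and $t\mapsto M(tA+B)$ has only real roots for every $B$. Its {\sl G\aa rding cone} $\G$ is the component of $\{M\neq0\}$ containing $I$. Harvey and Lawson [HL$_1$] introduced this class and solved the Dirichlet problem for every branch of $M(D^2u)=0$. Continuous right-hand sides were treated in [CP] and [HL$_2$].

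For the classical members of the class much more is known. Continuous solutions exist for all $0\le f\in L^p$ in the following ranges, where always $p\ge1$.
\begin{center}
\begin{tabular}{lll}
real Monge--Amp\`ere & $p\ge1$ & Alexandrov [Al]\\
real $k$-Hessian on $\R^n$ & $p>n/2k$ & Trudinger [T], Trudinger--Wang [TW]\\
complex Monge--Amp\`ere & $p>1$ & Ko\l odziej [K]\\
complex $k$-Hessian on $\mathbf C^\ell$ & $p>\ell/k$ & Dinew--Ko\l odziej [DK]\\
quaternionic Monge--Amp\`ere & $p>2$ & Sroka [S]
\end{tabular}
\end{center}
The proofs use the special structure of these operators. In particular, Ko\l odziej's theorem rests on pluripotential theory, and the last two results are obtained by comparison with the complex Monge--Amp\`ere equation. For a general $M$ the available tool has been comparison with the real determinant [HL$_3$], [HP]. This assumes that $\nabla M(I)$ is a multiple of $I$, and gives estimates for $p\ge n/m$, which is twice the threshold in each of the last three cases.

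We show that the exact threshold can be read off from G\aa rding's theory alone. For a subspace $W\subset\R^n$ with orthogonal projection $P_W$, let $\rk W$ be the degree of $t\mapsto M(I+tP_W)$, and set
\begin{equation}\label{rho}
\rho=\rho(M)=\max_{W\neq\{0\}}\frac{\dim W}{\rk W}.
\end{equation}
We assume that $M$ is {\sl complete}, meaning that $\rk W\geq1$ for $W\ne\{0\}$. This only excludes operators which ignore one of the variables. We say that $M$ is of {\sl divergence type} if every line has rank at most one. These are the Dirichlet--G\aa rding polynomials which are linear combinations of minors. They are also exactly the ones for which $M(D^2u)$ has a weakly continuous extension to continuous subsolutions (Proposition \ref{measure} and Remark \ref{converse}). The main result, Theorem \ref{main}, states that

\begin{quote}{\sl
For a complete Dirichlet--G\aa rding polynomial of divergence type, a strictly $\G$-convex domain, and $1\le p<\infty$, the Dirichlet problem for \eqref{eq} has a continuous solution for all $0\le f\in L^p$ and all continuous boundary values if and only if $p>\rho/2$. This is also the exact range of the Alexandrov maximum principle.}
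\end{quote}
The solution is unique and depends continuously on the data. If $p>1$ and the boundary values are H\"older continuous, so is the solution.

When $\nabla M(I)$ is a multiple of $I$ we have $\rho=n/m$, which accounts for every line of the table. In general the maximum in \eqref{rho} may be attained only on a proper subspace. For example, each homogeneous multiaffine stable polynomial gives a Hessian equation, whose threshold is half the fractional arboricity of the associated matroid.

The proof has an algebraic half and an analytic half. In Section 2 we consider the mixed forms $\mu_j=M(D^2u,\dots,D^2u,Q,\dots,Q)$, with $j$ copies of $D^2u$ and a suitable constant matrix $Q$. For any $\kappa>\rho$ we arrange that $\mu_j$ behaves like the mass of a stationary varifold of dimension at least $n-j\kappa$. In Section 3 the resulting monotonicity formulas are used to compare the integral of a power of the density of $\mu_j$ with the same integral for $\mu_{j+1}$. After $m$ steps this bounds the volume of a sublevel set of $u$ by a power of its $M$-mass. Sections 4 and 5 deduce the main theorem.

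Section 6 contains examples, and extends the maximum principle to a family of operators which are not of divergence type. This yields a result on linear equations (Corollary \ref{phases}). If a measurable coefficient matrix stays in the convex hull of $N$ positive definite matrices, then the maximum principle holds in $L^q$ as soon as $q>n/2$ and $q\ge N$. By contrast, when only the ellipticity ratio is prescribed, the optimal exponent tends to $n$ as the ratio grows; see [CTW] and [HW]. For an arbitrary Dirichlet--G\aa rding polynomial, such as the Lagrangian operator of [HL$_1$], we prove only that the condition $p>\rho/2$ is necessary for the maximum principle.

\medskip\noindent
{\bf Historical Note.} Several ingredients are adapted from earlier work. Passing from a volume estimate to a uniform estimate is the method of De Giorgi and Ko\l odziej. Lemma \ref{mono} is a monotonicity formula of the kind used by Lelong and by Michael and Simon [MS]. The choice of coordinates in Proposition \ref{coords} is related to Gurvits' capacity [Gur] and to [HL$_3$], and \eqref{rho} resembles the Brascamp--Lieb finiteness condition of [BCCT]. The appendices follow [BT], [TW] and [GKZ]. The new steps are Lemma \ref{pointwise} and the iteration in Section 3.

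\section{Polynomials of Divergence Type}

\head{Preliminaries}

We write $\ip AB=\tr AB$, and $\xi^2=\xi\otimes\xi$ for $\xi\in\R^n$. The complete polarization of $M$ is denoted by $M(A_1,\dots,A_m)$, and $A^{[j]}$ stands for $j$ copies of $A$. We use the following facts from G\aa rding's theory ([G]; see Section 2 and Theorem B.4 of [HL$_1$]).
\begin{itemize}
\item[(G1)] $\G$ is an open convex cone, and $M$ is hyperbolic in each direction of $\G$.
\item[(G2)] $M^{1/m}$ is concave on $\Gb$.
\item[(G3)] $M(A_1,\dots,A_m)\ge0$ for $A_1,\dots,A_m\in\Gb$. In particular, $M(A+B)\ge M(A)+M(B)$ for $A,B\in\Gb$.
\item[(G4)] For $Q\in\G$ one has $M(Q+tB)=M(Q)\prod_{i=1}^m(1+t\lambda_i)$, where the $Q$-eigenvalues $\lambda_i$ of $B$ are real. They are all $\ge 0$ exactly when $B\in\Gb$. The number of non-zero $\lambda_i$, called the rank of $B$, is independent of $Q$.
\end{itemize}
Let $M^+$ be the continuous function equal to $M$ on $\G$ and to $0$ elsewhere. It is monotone: $M^+(A+B)\ge M^+(A)$ for $B\in\Gb$, and in particular for $B\ge0$. Consequently every $B\ge0$ with range $W$ has rank $\rk W$, and $\rho$ is unchanged by linear changes of coordinates.

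For $Q\in\G$ define the symmetric matrix $\tau_Q$ by
$$\ip{\tau_Q}B=\frac d{dt}\log M(Q+tB)\Big|_{t=0}=\sum\lambda_i .$$
Then $\ip{\tau_Q}Q=m$, and $\ip{\tau_Q}B\ge0$ for $B\in\Gb$. Since $M$ is complete, $\tau_Q$ is positive definite.

\begin{lemma}\label{central}
If $\tau_I$ is a multiple of $I$, then $\rho=n/m$.
\end{lemma}
\begin{proof}
Here $\tau_I=\frac mnI$. Since $0\le P_W\le I$, the $I$-eigenvalues of $P_W$ lie in $[0,1]$. Hence $\rk W\ge\ip{\tau_I}{P_W}=\frac mn\dim W$, with equality for $W=\R^n$.
\end{proof}

\head{The Divergence Structure}

From here to the end of Section 4, and in the appendices, {\sl $M$ is complete and of divergence type}. Thus $\rho\ge1$. By (G4) the function $t\mapsto M(A+t\xi^2)$ is affine for $A\in\G$, hence for all $A$. If $m\geq2$, this says that
\begin{equation}\label{null}
M(\xi^2,\xi^2,A_3,\dots,A_m)=0\qquad\text{for all }\xi,A_3,\dots,A_m.
\end{equation}

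\begin{lemma}\label{divfree}
Let $u_2,\dots,u_m$ be smooth, and define the symmetric matrix field $a$ by $\ip aB=M(B,D^2u_2,\dots,D^2u_m)$. Then $\sum_l\partial_la_{kl}=0$. Hence
\begin{equation}\label{parts}
\int w\,\ip a{D^2\psi}=\int\psi\,\ip a{D^2w}
\end{equation}
for smooth $w$ and $\psi$, one of which has compact support.
\end{lemma}
\begin{proof}
Let $\circ$ denote the symmetric product. The divergence is the sum over $i$ of the terms $\sum_lM(e_k\circ e_l,\partial_lD^2u_i,\dots)$. With the remaining arguments frozen, such a term is a linear function of the symmetric $3$-tensor $D^3u_i$. On the tensor $\xi\otimes\xi\otimes\xi$ its value is $M(e_k\circ\xi,\xi^2,\dots)$, and this vanishes, as one sees by differentiating \eqref{null} in $\xi$. These tensors span all symmetric $3$-tensors.
\end{proof}

Minors are affine along rank-one lines, so a Dirichlet--G\aa rding polynomial which is a linear combination of minors is of divergence type. The converse, which we do not need, follows from Lemma \ref{divfree} and the classification of null Lagrangians in [BCO].

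\head{A Choice of Coordinates}

\begin{prop}\label{coords}
Let $\kappa>\rho$. After a linear change of coordinates on $\R^n$, and multiplication of $M$ by a positive constant, there is a matrix $Q$ with
\begin{equation}\label{normal}
M(Q)=1,\qquad\tau_Q=I,\qquad Q\ge\kappa^{-1}I.
\end{equation}
\end{prop}
\begin{proof}
We first show that for some $c>0$,
\begin{equation}\label{major}
M(A)\ge c\,(\det A)^{1/\rho}\qquad\text{for all }A\ge I.
\end{equation}
Fix an orthonormal basis $e_1,\dots,e_n$. The polynomial
$$h(t)=M\Big(\sum t_ie_i^2\Big)=\sum_{|B|=m}c_B\prod_{i\in B}t_i$$
is multiaffine, and $c_B\ge0$ by (G3). It is {\sl stable}, that is, non-zero when all $\operatorname{Im}t_i>0$, because $M$ is hyperbolic in every positive definite direction. By [COSW, Theorem 7.1], the sets $B$ with $c_B\neq0$ in a homogeneous multiaffine stable polynomial are the bases of a matroid. The matroid rank of a set $S$ is $\max\{|B\cap S|:c_B>0\}$. This equals $\rk W$ for $W=\operatorname{span}\{e_i:i\in S\}$, so it is at least $|S|/\rho$.

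By Edmonds' theorem [E], a vector $x\ge0$ with $\sum_{i\in S}x_i\le\operatorname{rank}S$ for all $S$ is a convex combination of indicator vectors of independent sets. Thus $(1/\rho,\dots,1/\rho)=\sum_J\alpha_J\mathbf 1_J$ is such a combination. For each $J$ choose a basis $B(J)\supset J$. If all $t_i\ge1$, then $h(t)\ge c_{B(J)}\prod_{i\in J}t_i$. Taking the geometric mean with weights $\alpha_J$ gives
$$h(t)\ge\Big(\min_Jc_{B(J)}\Big)\prod_i t_i^{1/\rho}.$$
The coefficients $c_{B(J)}$ remain bounded below for nearby orthonormal bases. Since ${\rm O}(n)$ is compact, \eqref{major} follows.

By \eqref{major}, the function $\log M(A)-\kappa^{-1}\log\det A$ tends to $+\infty$ at infinity on the closed set $\{A\ge I\}$. Let $Q_0$ be a minimum point. The derivative there in each direction $\xi^2$ is non-negative, so $\tau_{Q_0}\ge\kappa^{-1}Q_0^{-1}$. Put $T=\tau_{Q_0}^{1/2}$. The substitution $x=Ty$ replaces $M(A)$ by $M(T^{-1}AT^{-1})$. After division by $M(Q_0)$, this polynomial satisfies \eqref{normal} with $Q=TQ_0T$.
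\end{proof}

\head{A Basic Inequality}

Assume \eqref{normal}, and define
$$d_j=\max\{n-j\kappa,\ 1/m\}\quad(0\le j<m),\qquad d_m=0.$$
Since $\kappa>\rho\ge\max\{1,n/m\}$, we have
\begin{equation}\label{drop}
d_0=n\qquad\text{and}\qquad 0\le d_j-d_{j+1}\le\kappa\quad(0\le j<m).
\end{equation}
For $A\in\Gb$ define numbers $\mu_j\ge0$ $(0\le j\le m)$ and symmetric matrices $a_j$ $(0\le j<m)$ by
\begin{equation}\label{mu}
\mu_j=M(A^{[j]},Q^{[m-j]}),\qquad\ip{a_j}B=(m-j)\,M(A^{[j]},Q^{[m-j-1]},B).
\end{equation}
Thus $\mu_0=1$, $\mu_m=M(A)$, $\ip{a_j}Q=(m-j)\mu_j$ and $\ip{a_j}A=(m-j)\mu_{j+1}$.

\begin{lemma}\label{pointwise}
For $0\le j<m$ one has
$$0\le a_j\le\mu_jI\qquad\text{and}\qquad\tr a_j\ge d_j\,\mu_j.$$
\end{lemma}
\begin{proof}
That $a_j\ge0$ follows from (G3). Let $e$ be a unit vector. The function $M(Q-se^2)$ is affine in $s$, so it equals $1-s$ by \eqref{normal}. Hence $Q-se^2\in\G$ for $0\le s<1$, and $Q-e^2\in\Gb$. By (G3) and \eqref{null},
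$$0\le M\big(A^{[j]},(Q-e^2)^{[m-j]}\big)=\mu_j-\ip{a_j}{e^2}.$$
Thus $\mu_jI-a_j\ge0$. Since $\tr Q=\ip{\tau_Q}Q=m$ and $I\le\kappa Q$,
$$n\mu_j-\tr a_j\le\kappa\,\ip{\mu_jI-a_j}Q=\kappa\big(m-(m-j)\big)\mu_j=j\kappa\,\mu_j.$$
Finally, $Q\le mI$ gives $m\tr a_j\ge\ip{a_j}Q\ge\mu_j$.
\end{proof}

\section{The Volume of Sublevel Sets}

This section proves the estimate on which everything else depends. Lebesgue measure is denoted by $|\cdot|$.

\begin{theorem}\label{volume}
Let $\beta>0$ satisfy $\beta(\rho-2)<2$. Suppose that $v$ is smooth on an open set $X\subset\R^n$ with $D^2v\in\Gb$, and that $U=\{v<0\}$ is relatively compact in $X$ and has diameter at most $R$. Then for all $s>0$,
\begin{equation}\label{vol}
\big|\{v<-s\}\big|\le C\left(\frac1{s^m}\int_UM(D^2v)\right)^{1+\beta}.
\end{equation}
If $\rho<2$, then in addition
\begin{equation}\label{alex}
\{v<-s\}\ne\emptyset\quad\Longrightarrow\quad s^m\le C\int_UM(D^2v).
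\end{equation}
The constant $C$ depends only on $M$, $\beta$ and $R$.
\end{theorem}

Choose $\kappa>\rho$ with $\beta(\kappa-2)<2$, and with $\kappa<2$ if $\rho<2$. Adopt the coordinates of Proposition \ref{coords}. By dilating $\R^n$ and multiplying $v$ by a constant, we may assume that $\operatorname{diam}U\le1$ and $s=m$.

Define $\mu_j$ and $a_j$ by \eqref{mu} with $A=D^2v(x)$. For $0\le j\le m$ set
$$U_j=\{v<j-m\},\qquad d\nu_j=\mathbf 1_{U_j}\,\mu_j\,dx,\qquad\Theta_j(x)=\sup_{0<r\le3}\frac{\nu_j(B(x,r))}{r^{d_j}},$$
where the balls are open. Thus $U_0=\{v<-s\}$ and $U_m=U$. Each $\Theta_j$ is lower semicontinuous. It is also finite, since $\nu_j$ has bounded density and $d_j\le n$.

\head{Monotonicity}

\begin{lemma}\label{mono}
For $0\le j<m$ and $x\in U$,
$$\Theta_j(x)\le C\int_0^1t^{1-d_j}\,\nu_{j+1}(B(x,t))\,dt.$$
\end{lemma}
\begin{proof}
Take $x=0$, write $d=d_j>0$, and fix $r>0$. Put
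$$g(t)=(t^2+r^2)^{-d/2},\qquad\psi(y)=\int_{|y|}^1t\,g(t)\,dt.$$
The function $\psi$ is smooth, and $\psi\ge0$ on $\overline U$. At $y=te$ with $|e|=1$ and $t\ge0$, its Hessian is $-gI-tg'e^2$. Since $g\ge0\ge g'$, Lemma \ref{pointwise} gives
\begin{equation}\label{psi}
-\ip{a_j}{D^2\psi}\ \ge\ (d\,g+tg')\,\mu_j\ =\ \frac{d\,r^2\,\mu_j}{(t^2+r^2)^{1+d/2}}\ \ge\ c\,r^{-d}\,\mu_j\,\mathbf 1_{B(0,r)}.
\end{equation}
Fix a smooth convex function $\chi$ on $\R$ which vanishes on $(-\infty,0]$ and satisfies $0\le\chi'\le1$ and $\chi(1)>0$. The function $w=\chi(j+1-m-v)$ is non-negative, vanishes outside $U_{j+1}$, and is at least $\chi(1)$ on $U_j$. Moreover,
\begin{equation}\label{w}
-\ip{a_j}{D^2w}=\chi'\ip{a_j}{D^2v}-\chi''\ip{a_j}{(\nabla v)^2}\le m\,\mu_{j+1}\mathbf 1_{U_{j+1}}.
\end{equation}
Multiply \eqref{psi} by $w$ and \eqref{w} by $\psi$, and integrate. By \eqref{parts} the left-hand sides agree. Hence
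$$c\,\chi(1)\,r^{-d}\nu_j(B(0,r))\le m\int\psi\,d\nu_{j+1}=m\int_0^1t\,g(t)\,\nu_{j+1}(B(0,t))\,dt.$$
It remains to note that $g(t)\le t^{-d}$.
\end{proof}

\head{The Iteration}

\begin{lemma}\label{step}
For $0\le j<m$,
$$\int\Theta_j^\beta\,d\nu_j\le C\int\Theta_{j+1}^\beta\,d\nu_{j+1}.$$
\end{lemma}
\begin{proof}
Write $d=d_j$. Since $\beta(\kappa-2)<2$, we can choose $\e>0$ so that
$$\gamma=2-\e+\beta(2-\e-\kappa)>0.$$
Let $t$ run through $1,\frac12,\frac14,\dots$. By Lemma \ref{mono},
$$\Theta_j(x)\le C\sum_tt^{2-d}\,\nu_{j+1}(B(x,t))\qquad\text{for }x\in U.$$
Since $\sum_tt^\e<\infty$, there is a constant $C_1$ such that $U$ is covered by the sets
$$E_t=\big\{x\in U:\ \Theta_j(x)\le C_1\,t^{2-\e-d}\,\nu_{j+1}(B(x,t))\big\}.$$

Fix $t$, and tile $\R^n$ by cubes $Z$ of diameter $t/2$. Let $Z^*$ be the open $t$-neighborhood of $Z$. Then
$$Z\subset B(x,t)\subset Z^*\subset B(y,3t)\qquad\text{for all }x\in Z,\ y\in Z^*.$$
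Suppose that $Z$ meets $E_t$, and put $N=\nu_{j+1}(Z^*)$. For each $x\in Z\cap E_t$ we have
$$\Theta_j(x)\le C_1t^{2-\e-d}N\qquad\text{and}\qquad\nu_j(Z)\le t^d\,\Theta_j(x)\le C_1t^{2-\e}N.$$
On the other hand, \eqref{drop} shows that for each $y\in Z^*$,
$$t^{\kappa-d}N\le t^{-d_{j+1}}N\le 3^n\,\Theta_{j+1}(y).$$
Combining these three inequalities gives
$$\int_{Z\cap E_t}\Theta_j^\beta\,d\nu_j\ \le\ C\,t^\gamma\,(t^{\kappa-d}N)^\beta N\ \le\ C\,t^\gamma\int_{Z^*}\Theta_{j+1}^\beta\,d\nu_{j+1}.$$
The overlap of the sets $Z^*$ is bounded in terms of $n$. Now sum over $Z$, and then over $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
Since $\mu_0=1$ and $d_0=n$, we have $\Theta_0\ge|B(0,1)|$ on the open set $U_0$. Since $d_m=0$, we have $\Theta_m\le\nu_m(\R^n)=\int_UM(D^2v)$. Applying Lemma \ref{step} $m$ times yields
$$|U_0|\le C\int\Theta_0^\beta\,d\nu_0\le C\int\Theta_m^\beta\,d\nu_m\le C\,\nu_m(\R^n)^{1+\beta},$$
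which is \eqref{vol}. If $\kappa<2$, then Lemma \ref{mono} and \eqref{drop} give $\Theta_j\le C\,\Theta_{j+1}\int_0^1t^{1-\kappa}dt$ on $U$, and the integral converges. Thus $\Theta_0\le C\Theta_m$ on $U$. Evaluating at a point of $U_0$ proves \eqref{alex}.
\end{proof}

\section{The Dirichlet Problem}

\head{Admissible Functions}

\begin{definition}
A continuous function $u$ is {\bf admissible} if $\ip a{D^2u}\ge0$, in the sense of distributions, for every positive definite matrix $a$ in the polar cone of $\G$. A bounded domain $\Omega$ is {\bf strictly $\G$-convex} if it has a smooth defining function $\eta$ with $D^2\eta\in\G$ on $\overline\Omega$.
\end{definition}

The polar cone $\{a:\ip aB\ge0\text{ for all }B\in\G\}$ consists of positive semidefinite matrices and contains $\tau_I>0$. Its positive definite elements are therefore dense in it, and $u$ is admissible exactly when its mollifications $u_\delta$ satisfy $D^2u_\delta\in\Gb$. Each operator $\ip a{D^2\,\cdot\,}$ with $a>0$ is a Laplacian. Hence admissible functions are closed under sums, maxima and locally uniform limits, and they obey the maximum principle. They are the continuous $\Gb$-subharmonic functions of [HL$_1$]: every $C^2$ function touching from above has its Hessian in $\Gb$ at the point of contact.

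The next proposition is proved in Appendix A.

\begin{prop}\label{measure}
\

{\rm(a)} Each admissible $u$ has a locally defined Radon measure $M[u]\ge0$, which equals $M(D^2u)\,dx$ if $u\in C^{1,1}$ and is weakly continuous under locally uniform convergence. Moreover, $M[u+v]\ge M[u]+M[v]$.

{\rm(b) (Comparison.)} Let $X$ be bounded and open, and let $u,v\in C(\overline X)$ be admissible in $X$. If $M[v]\ge M[u]$ in $X$ and $v\le u$ on $\partial X$, then $v\le u$ in $X$.

{\rm(c)} If $\Omega$ is strictly $\G$-convex, $\varphi\in C(\partial\Omega)$ and $0\le f\in C(\overline\Omega)$, then there is an admissible $u\in C(\overline\Omega)$ with
\begin{equation}\label{DP}
M[u]=f\,dx\ \text{ in }\Omega,\qquad u=\varphi\ \text{ on }\partial\Omega.
\end{equation}
\end{prop}

\begin{remark}\label{converse}
Part (a) fails for every Dirichlet--G\aa rding polynomial which is not of divergence type. Suppose that $\xi^2$ has rank at least two. By (G4), $M(I+t\xi^2)$ is strictly convex near $t=0$. Fix a small $\delta>0$. The convex functions $\frac12|x|^2+\delta\e^2\cos(\xi\cdot x/\e)$ converge uniformly to $\frac12|x|^2$ as $\e\to0$, but their images under the operator converge weakly to a constant larger than $M(I)$.
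\end{remark}

\head{Existence and Uniqueness}

\begin{theorem}[The Main Theorem]\label{main}
Let $M$ be a complete Dirichlet--G\aa rding polynomial of divergence type and degree $m$. Let $\Omega$ be strictly $\G$-convex, and let $1\le p<\infty$. The following are equivalent.
\begin{enumerate}
\item[\rm(1)] $p>\rho/2$, that is, $\dim W<2p\,\rk W$ for every subspace $W\ne\{0\}$.
\item[\rm(2)] For all $\varphi\in C(\partial\Omega)$ and $0\le f\in L^p(\Omega)$, the problem \eqref{DP} has an admissible solution $u\in C(\overline\Omega)$.
\item[\rm(3)] There is a constant $C$ such that, for every open $X\subset\Omega$ and every $u\in C^2(X)\cap C(\overline X)$ with $u\ge0$ on $\partial X$,
\begin{equation}\label{ABP}
\sup_X(-u)\le C\,\|M^+(D^2u)\|_{L^p(X)}^{1/m}.
\end{equation}
\end{enumerate}
When these hold, the solution is unique, and the solutions for two sets of data satisfy
\begin{equation}\label{stab}
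\|u_1-u_2\|_\infty\le\|\varphi_1-\varphi_2\|_\infty+C\,\|f_1-f_2\|_{L^p}^{1/m}.
\end{equation}
If in addition $p>1$ and $\varphi$ is H\"older continuous, then $u$ is H\"older continuous on $\overline\Omega$.
\end{theorem}

We prove $(1)\Rightarrow(2)\Rightarrow(3)$ here. The implication $(3)\Rightarrow(1)$ is Proposition \ref{sharp}, and the last assertion is proved in Appendix B. Two lemmas are needed.

\begin{lemma}\label{apriori}
Assume {\rm(1)}. If $u\in C(\overline\Omega)$ is admissible, $u=0$ on $\partial\Omega$, and $M[u]=f\,dx$ with $f\in L^p(\Omega)$, then $\|u\|_\infty\le C\|f\|_{L^p}^{1/m}$, where $C$ depends only on $M$, $p$ and $\Omega$.
\end{lemma}
\begin{proof}
We have $u\le0$. By homogeneity it suffices to bound $-u$ when $\|f\|_{L^p}\le1$. Fix $t\ge0$ and $s>0$. Let $X$ be a relatively compact neighborhood in $\Omega$ of the compact set $K=\{u\le-t-s/6\}$. For small $\delta$ the smooth function $v=u_\delta+t+s/3$ on $X$ satisfies
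$$\{u<-t-s\}\subset\{v<-s/2\}\qquad\text{and}\qquad\{v<0\}\subset K.$$
By weak continuity, $\limsup_{\delta\to0}\int_KM(D^2u_\delta)\le\int_Kf$.

If $p=1$, then $\rho<2$, and \eqref{alex} with $t=0$ gives the bound. If $p>1$, then (1) allows us to choose $\beta>1/(p-1)$ with $\beta(\rho-2)<2$. Put $V(t)=|\{u<-t\}|$. By \eqref{vol} and H\"older's inequality,
$$V(t+s)\le Cs^{-\alpha}V(t)^\theta,\qquad\text{where }\alpha=m(1+\beta),\quad\theta=(1+\beta)(1-1/p)>1.$$
Let $\lambda=\alpha/(\theta-1)$, and choose $T$ with $C\,2^{\alpha+\lambda}|\Omega|^{\theta-1}\le T^\alpha$. Induction on $i$ gives $V(T-2^{-i}T)\le2^{-i\lambda}|\Omega|$. Hence $V(T)=0$, and $u\ge-T$ by continuity.
\end{proof}

\begin{lemma}\label{touch}
Let $X$ be bounded and open. Suppose that $v\in C(\overline X)$ is admissible, that $u\in C^2(X)\cap C(\overline X)$, and that $M[v]\ge M^+(D^2u)\,dx$. If $v\le u$ on $\partial X$, then $v\le u$ in $X$.
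\end{lemma}
\begin{proof}
Otherwise $v-u+\delta|x|^2$ has an interior maximum point $x_0$ for some $\delta>0$. Then $A=D^2u(x_0)-2\delta I\in\Gb$. Let $P$ be the second-order Taylor polynomial at $x_0$ of $u-\delta|x|^2+\frac\delta2|x-x_0|^2$. Then $v-P$ has a strict local maximum at $x_0$. Also $D^2P=A+\delta I\in\G$, and
$$M(A+\delta I)<M(A+2\delta I)=M^+(D^2u(x_0)).$$
Thus $M[P]\le M[v]$ on a small ball about $x_0$, and the strict maximum contradicts Proposition \ref{measure}(b).
\end{proof}

\begin{proof}[Proof that $(1)\Rightarrow(2)$]
Uniqueness follows from Proposition \ref{measure}(b). Let $u_1,u_2$ be the solutions for continuous data $(\varphi_1,f_1)$ and $(\varphi_2,f_2)$, and let $w$ be the solution for $(0,|f_1-f_2|)$. Then $M[u_1+w]\ge M[u_2]$, so $u_1+w-\|\varphi_1-\varphi_2\|_\infty\le u_2$ by comparison. Lemma \ref{apriori} and symmetry give \eqref{stab} for continuous data.

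Now approximate $f$ in $L^p$ by non-negative continuous functions. By \eqref{stab} the corresponding solutions converge uniformly, and by Proposition \ref{measure}(a) the limit solves \eqref{DP}. The estimate \eqref{stab} passes to the limit.
\end{proof}

\begin{proof}[Proof that $(2)\Rightarrow(3)$]
Suppose that (3) fails. By homogeneity there are $X_i$ and $u_i$ as in (3) such that $\inf u_i\le-i$, while $f_i=\mathbf 1_{X_i}M^+(D^2u_i)$ has $L^p$ norm at most $2^{-i}$. Let $v$ solve \eqref{DP} with $\varphi=0$ and $f=\sum f_i$. Since $v\le0$, Lemma \ref{touch} gives $v\le u_i$ on $X_i$ for every $i$. This is impossible, because $v$ is bounded.
\end{proof}

\section{Necessity of the Rank Condition}

The counterexamples do not use the divergence structure.

\begin{prop}\label{sharp}
Let $M$ be any complete Dirichlet--G\aa rding polynomial, and let $p\ge1$. If some subspace $W\neq\{0\}$ has $\dim W\ge2p\,\rk W$, then statement {\rm(3)} of Theorem \ref{main} is false for every domain $\Omega$.
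\end{prop}
\begin{proof}
After a translation and a dilation, $\Omega$ contains the unit ball. Write $k=\dim W$, $r=\rk W$ and $y=P_Wx$. On functions of $y$, the operator $\ip{\tau_I}{D^2\,\cdot\,}$ is the Laplacian of some euclidean norm $\|y\|$ on $W$.

Fix a smooth $\zeta:\R\to[0,1]$ which equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For large $L$ put
$$\chi(y)=-\zeta\Big(\frac1L\log\frac1{\|y\|}\Big),\qquad u(x)=\chi(y)+|x|^2,\qquad X=\{u<0\},$$
with $\chi(0)=-1$. Then $u$ is smooth, $u(0)=-1$, and $u=0$ on $\partial X$. Since $X\subset\{|x|<1,\ \|y\|<e^{-L}\}$, we have $|X|\to0$ as $L\to\infty$. It suffices to show that $\|M^+(D^2u)\|_{L^p(X)}\to0$.

The Hessian of $\chi$ is supported in $e^{-2L}\le\|y\|\le e^{-L}$, where $|D^2\chi|\le CL^{-1}\|y\|^{-2}$. By monotonicity and the definition of rank,
$$M^+(D^2u)\le M\big(2I+|D^2\chi|P_W\big)\le C(1+|D^2\chi|)^r.$$
Therefore
$$\int_XM^+(D^2u)^p\le C|X|+CL^{1-pr}e^{-L(k-2pr)}.$$
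This tends to zero unless $p=r=1$ and $k=2$.

In the remaining case consider the polynomial $B\mapsto M(2I+B)$ on $\Sym(W)$. Its homogeneous parts of degree $\ge2$ vanish on the positive definite elements of $\Sym(W)$, which have rank one. So they vanish identically, and
$$M(D^2u)=M(2I)\big(1+\tfrac12\ip{\tau_I}{D^2\chi}\big).$$
Since $\log\|y\|$ is harmonic in dimension two, $|\ip{\tau_I}{D^2\chi}|\le CL^{-2}\|y\|^{-2}$. Hence $\int_XM^+(D^2u)\le C|X|+C/L\to0$.
\end{proof}

\section{Examples and Further Operators}

\head{Examples of Divergence Type}

In each example it is understood that $p\ge1$.

\begin{example}[Real, Complex and Quaternionic Hessians]
Let $\mathbf K$ be $\R$, $\mathbf C$ or $\mathbf H$, of real dimension $\delta$. On $\mathbf K^\ell$ let $M(A)$ be the $k$th elementary symmetric function of the eigenvalues of the $\mathbf K$-hermitian part of $A$. This is a Dirichlet--G\aa rding polynomial [HL$_1$, Section 5]. The hermitian part of $\xi^2$ has one non-zero eigenvalue, so $M$ is complete and of divergence type. Lemma \ref{central} gives $\rho=\delta\ell/k$. The condition is thus $p>\delta\ell/2k$, which contains the table in the Introduction.
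\end{example}

\begin{example}[Normed Bilinear Maps]
Let $\Phi:\R^a\times\R^b\to\R^c$ be bilinear with $|\Phi(\xi,\xi')|=|\xi||\xi'|$. For functions $u(x,y)$ on $\R^a\times\R^b$ put
$$M(D^2u)=\Delta_xu\,\Delta_yu-\Big|\sum_{i,j}\Phi(e_i,e_j)\,u_{x_iy_j}\Big|^2.$$
This is a Lorentzian form composed with a linear map which sends each non-zero $(\xi,\xi')^2$ to a forward null vector. Hence $M$ is a complete Dirichlet--G\aa rding polynomial of divergence type. Each factor of $\R^a\times\R^b$ has rank one. A subspace of dimension greater than $\max\{a,b\}$ meets both factors, and so has rank two. Therefore $\rho=\max\{a,b\}$.

For Alesker's octonionic Monge--Amp\`ere operator [A], where $a=b=8$, the exact condition is $p>4$. For Donaldson's operator $u_{tt}\Delta_yu-|\nabla_yu_t|^2$ on $\R\times\R^b$ [D], it is $p>b/2$. Here isotropic scaling would only predict $p>(b+1)/4$.
\end{example}

\begin{example}[Principal Minors and Matroids]\label{lpm}
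Let $h(t)=\sum_{|B|=m}c_B\prod_{i\in B}t_i$ be a non-zero stable polynomial with $c_B\ge0$. Its {\sl minor lift} is $H(A)=\sum c_B\det A_B$, where $A_B$ is the principal submatrix. Blekherman, Kummer, Sanyal, Shu and Sun [BKSSS, Theorem 2.1 and Corollary 2.2] proved that $H$ is a Dirichlet--G\aa rding polynomial, and that
\begin{equation}\label{hadamard}
H(A)\le h(A_{11},A_{22},\dots)\qquad\text{for all $A$ in the G\aa rding cone of $H$}.
\end{equation}
Suppose that every variable occurs in $h$. We claim that
$$\rho(H)=\max_{S\ne\emptyset}\frac{|S|}{\operatorname{rank}S},$$
the fractional arboricity of the matroid of $h$. Indeed, $\rk W$ is the largest rank of a submatrix $(P_W)_B$ with $c_B>0$. For the coordinate subspace $\R^S$ this equals $\operatorname{rank}S$. A general $W$ projects isomorphically onto some $\R^S$, and then $\rk W\ge\operatorname{rank}S$.
\end{example}

\head{Stable Polynomials in Linear Operators}

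The estimate \eqref{ABP} passes from $M$ to any operator which dominates $M^+$. This reaches a large family of operators with no divergence structure.

\begin{theorem}\label{minorant}
Let $h(t_1,\dots,t_N)$ be a non-zero homogeneous stable polynomial of degree $1\le m\le n$ with non-negative coefficients. Let $b_1,\dots,b_N$ be positive definite, and put $G(A)=h(\ip{b_1}A,\dots,\ip{b_N}A)$. Then there is a complete Dirichlet--G\aa rding polynomial $M$ of divergence type and degree $m$ with
$$\rho(M)=n/m\qquad\text{and}\qquad M^+\le G^+.$$
Consequently, for $1\le p<\infty$, the estimate \eqref{ABP} holds for $G$ if and only if $p>n/2m$.
\end{theorem}
\begin{proof}
Since $h$ is stable, $G$ is a Dirichlet--G\aa rding polynomial, and it is clearly complete. Write $b_k=\sum_{i=1}^nv_{ki}^2$, where $v_{k1},\dots,v_{kn}$ is a basis of $\R^n$. Substitute $t_k=\sum_it_{ki}$ in $h$, and polarize each variable $t_{ki}$ into $m$ variables $t_{ki1},\dots,t_{kim}$. The resulting multiaffine polynomial $\tilde h$ is stable by the Grace--Walsh--Szeg\H o theorem (see [COSW, Section 2.5]). Let $H$ be its minor lift. Let $V$ be the matrix whose column with index $(k,i,l)$ is $v_{ki}$, and put
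$$M(A)=H(V^tAV).$$

Let $W$ be a subspace and $d=\min\{\dim W,m\}$. Take a monomial $t_{k_1}\cdots t_{k_m}$ occurring in $h$. We can successively choose independent vectors $v_{k_1i_1},\dots,v_{k_mi_m}$ so that the first $d$ have independent projections to $W$. The corresponding minor has a positive coefficient in $H$. At $A=I+tP_W$ with $t\ge0$, this minor is positive and has degree $d$ in $t$, while all the minors are non-negative and have degree at most $d$. Hence $M(I)>0$, and $M(I+tP_W)$ has degree $d$.

Since $V^tV\ge0$ and $H(V^tV)>0$, the matrix $V^tV$ lies in the open G\aa rding cone of $H$. So does $V^tAV$ for each $A>0$. Thus $M$ is a Dirichlet--G\aa rding polynomial, whose cone is the preimage of that of $H$. We have shown that $\rk W=\min\{\dim W,m\}$. Hence $M$ is complete and of divergence type, and $\rho(M)=n/m$.

The value of $\tilde h$ at the diagonal of $V^tAV$ is $G(A)$. If $A$ lies in the cone of $M$, then \eqref{hadamard} gives $G(A+sI)\ge M(A+sI)>0$ for all $s\ge0$. So $A$ lies in the cone of $G$, and $M^+\le G^+$. The last assertion follows from Theorem \ref{main} for $M$ on a large ball, and from Proposition \ref{sharp} for $G$ with $W=\R^n$.
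\end{proof}

\begin{cor}\label{phases}
Let $b_1,\dots,b_N$ be positive definite, where $N\le n$, and let $q<\infty$ satisfy $q>n/2$ and $q\ge N$. Let $X$ be bounded and open, and let $a(x)$ be measurable with values in the convex hull of the $b_k$. Then every $u\in C^2(X)\cap C(\overline X)$ with $u\ge0$ on $\partial X$ satisfies
$$\sup_X(-u)\le C\,\big\|\max\{\ip a{D^2u},0\}\big\|_{L^q(X)},$$
where $C$ depends only on the $b_k$, on $q$, and on the diameter of $X$.
\end{cor}
\begin{proof}
Choose $0<\e<1/N$ so small that each $b_k'=b_k-\e\sum_lb_l$ is positive definite. Then $b_k=b_k'+\frac\e{1-N\e}\sum_lb_l'$. The G\aa rding cone of $G(A)=\prod_k\ip{b_k'}A$ is the set where all the factors are positive. On this cone
$$\ip{a(x)}A\ge\e\sum_l\ip{b_l'}A\ge\e N\,G(A)^{1/N}.$$
Apply Theorem \ref{minorant} with $m=N$ and $p=q/N$.
\end{proof}

If $N\le n/2$, the range is $q>n/2$. This is the range for the Laplacian, and it cannot be enlarged.

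\appendix
\section{The Operator as a Measure}

This appendix proves Proposition \ref{measure}. The arguments for (a) and (b) are those of Bedford and Taylor [BT].

\begin{proof}[Proof of {\rm(a)}]
Let $u_1,\dots,u_j$ be smooth and admissible, and let $\zeta\ge0$ be a test function. Since $-CI\le D^2\zeta\le CI$, \eqref{parts} and (G3) give
$$\int\zeta\,M(D^2u_1,\dots,D^2u_j,I^{[m-j]})\le C\sup_{\operatorname{supp}\zeta}|u_j|\int_{\operatorname{supp}\zeta}M(D^2u_1,\dots,D^2u_{j-1},I^{[m-j+1]}).$$
By induction on $j$, all these mixed forms have mass on compact sets bounded in terms of local sup norms. Next, for smooth admissible $u,v$ and any test function $\zeta$, \eqref{parts} gives
\begin{equation}\label{telescope}
\int\zeta\,\big(M(D^2u)-M(D^2v)\big)=\sum_{j=0}^{m-1}\int(u-v)\,M\big(D^2\zeta,(D^2u)^{[j]},(D^2v)^{[m-1-j]}\big).
\end{equation}
The right-hand side is at most $C\sup_{\operatorname{supp}\zeta}|u-v|$ in absolute value, where $C$ depends only on $\zeta$ and on local bounds for $u$ and $v$. Thus $M[u]=\lim M(D^2u_\delta)\,dx$ exists for every admissible $u$ and obeys the same estimate, which gives weak continuity. The formula for $u\in C^{1,1}$ follows by dominated convergence, and superadditivity follows from (G3).
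\end{proof}

\begin{proof}[Proof of {\rm(b)}]
Let $\tilde v=v+\delta(|x|^2-R^2)$, where $\delta>0$ and $R>\sup_X|x|$. The open set $Y=\{u<\tilde v\}$ is relatively compact in $X$. On $Y$ the function $w_\e=\max\{u+\e,\tilde v\}$ agrees with $u+\e$ outside a compact subset. Apply \eqref{telescope} to the mollifications of these two functions, with $\zeta=1$ near that subset. It follows that $M[w_\e](Y)=M[u](Y)<\infty$. Since $w_\e\to\tilde v$ uniformly on $Y$ as $\e\to 0$,
$$M[u](Y)\ge M[\tilde v](Y)\ge M[v](Y)+M(2\delta I)\,|Y|.$$
Hence $Y$ is empty. Now let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of {\rm(c)}]
The pair $(\Gb,M)$ satisfies the hypotheses of [HL$_2$, Theorems 2.7 and 3.5], with monotonicity cone $\Gb$ (see also [CP]). Indeed, the zero set of $M$ in $\Gb$ is $\partial\G$, and $M(A+sI)\ge M(A)+s^mM(I)$ for $A\in\Gb$ and $s>0$. These theorems provide a viscosity solution. This is a function $u\in C(\overline\Omega)$, equal to $\varphi$ on $\partial\Omega$, such that for $\psi\in C^2$ and $x\in\Omega$:
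\begin{itemize}
\item[(i)] if $\psi$ touches $u$ from above at $x$, then $D^2\psi(x)\in\Gb$ and $M(D^2\psi(x))\ge f(x)$;
\item[(ii)] if $\psi$ touches $u$ from below at $x$, then $M^+(D^2\psi(x))\le f(x)$.
\end{itemize}
By (i), $u$ is admissible. We must show that $M[u]=f\,dx$.

\medskip
{\sl The lower bound.} Let $\mathcal A$ be the set of positive definite $a$ with $\ip aB\ge M(B)^{1/m}$ on $\Gb$. By (G2), $M^{1/m}$ is the infimum on $\Gb$ of its linear majorants. Adding small multiples of $\tau_I$ shows that those in $\mathcal A$ suffice. For $a\in\mathcal A$, (i) gives $\ip a{D^2u}\ge f^{1/m}$ in the viscosity sense. For a Laplacian with continuous right-hand side, the viscosity and distributional inequalities are equivalent [I]. Mollifying, and then taking the infimum over $a$, gives $M(D^2u_\delta)^{1/m}\ge(f^{1/m})_\delta$. Hence $M[u]\ge f\,dx$.

\medskip
{\sl The upper bound.} Fix a ball $B(x_0,2r)$ with closure in $\Omega$. Choose $k(x)=\alpha|x-x_0|-\alpha'$ with $\alpha>0$, so that $k<u$ on $\overline{B(x_0,r)}$ and $k>u$ on $\partial B(x_0,2r)$. Let $w=\max\{u,k\}$ in $B(x_0,2r)$ and $w=k$ outside. Then $w$ is admissible and uniformly continuous on $\R^n$. For $\e>0$ put
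$$z(x)=\min_y\big\{w(y)+|x-y|^2/2\e\big\}.$$
Then $z-|x|^2/2\e$ is concave. There are numbers $\omega_\e\to0$ such that $w-\omega_\e\le z\le w$ and every minimizer $y$ satisfies $|x-y|\le\omega_\e$.

Let $v$ be the supremum of the family $\mathcal F$ of admissible functions on $\R^n$ which lie below $z$. Then $w-\omega_\e\le v\le w$. If $v_1,v_2\in\mathcal F$, $0\le t\le1$ and $h\in\R^n$, then
$$t\,v_1(x+(1-t)h)+(1-t)\,v_2(x-th)-t(1-t)|h|^2/2\e$$
again belongs to $\mathcal F$. Hence $v-|x|^2/2\e$ is concave. In particular $v$ is continuous, and it is admissible because the sub-mean value inequalities pass to suprema. The distributional inequalities $D^2v\le I/\e$ and $\ip{\tau_I}{D^2v}\ge0$ now show that $v\in C^{1,1}$.

Let $x\in B(x_0,r/2)$ be a point at which $v$ has a second-order Taylor polynomial $P$. Its Hessian $A$ lies in $\Gb$. If $A\in\partial\G$, then $M(A)=0$, so suppose that $A\in\G$. For small $\theta>0$ the polynomial $P_\theta=P-\theta|\cdot-x|^2$ is admissible, and it lies strictly below $v$ on a punctured neighborhood of $x$. If $v(x)<z(x)$, then replacing $v$ near $x$ by $\max\{v,P_\theta+c\}$, with $c>0$ small, would give a larger element of $\mathcal F$. So $v(x)=z(x)$, and $P_\theta$ touches $z$ from below at $x$.

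Consequently a translate of $P_\theta$, minus a constant, touches $w$ from below at a minimizer $y$. If $\omega_\e<r/2$, then $w=u$ near $y$. Applying (ii) and letting $\theta\to0$ gives $M(A)\le f(y)$. Thus $M(D^2v)\le f+o(1)$ almost everywhere on $B(x_0,r/2)$, uniformly as $\e\to0$. By (a), $M[u]\le f\,dx$ on this ball.
\end{proof}

\section{H\"older Continuity}

Here we prove the last assertion of Theorem \ref{main}, by the method of Guedj, Ko\l odziej and Zeriahi [GKZ]. Fix $p>p_0>\max\{1,\rho/2\}$. We use the coordinates of Proposition \ref{coords}, in which admissible functions are subharmonic. Mollifiers are radial, and $u_\delta$ is formed with one supported in $B(0,\delta)$. Thus $u_\delta\ge u$.

\begin{lemma}\label{holder}
Let $X$ be a smooth bounded domain. Suppose that $u\in C(\overline X)$ is admissible, that $M[u]=f\,dx$ with $f\in L^p(X)$, and that for some $0<\alpha\le1$,
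\begin{equation}\label{bdry}
|u(x)-u(y)|\le C|x-y|^\alpha\qquad\text{for }x\in\overline X,\ y\in\partial X.
\end{equation}
Then $u$ is H\"older continuous on $\overline X$.
\end{lemma}
\begin{proof}
Let $d(x)$ be the distance to $\partial X$, and let $X_\delta=\{x\in X:d(x)>\delta\}$. By \eqref{bdry}, $u_\delta-u\le C_0\delta^\alpha$ on $\partial X_\delta$. By Fubini's theorem,
$$\int_{X_\delta}(u_\delta-u)\le\|u\|_\infty\,|X\setminus X_{2\delta}|\le C\delta.$$
Put $c=C_0\delta^\alpha+\delta^{1/2}$. The set $Y=\{u_\delta-u>c\}$ is then relatively compact in $X_\delta$, and $|Y|\le C\delta^{1/2}$.

On a fixed ball containing $\overline X$, solve $M[w]=f\mathbf 1_Y\,dx$ with zero boundary values. By Lemma \ref{apriori} with exponent $p_0$, and H\"older's inequality, $\|w\|_\infty$ is at most a constant times a positive power of $\delta$. Comparison on $Y$ gives $u_\delta+w-c\le u$. Hence for some $0<\gamma<\alpha$,
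\begin{equation}\label{close}
0\le u_\delta-u\le C\delta^\gamma\qquad\text{on }X_\delta.
\end{equation}

Since $u_\delta-u_{2\delta}=(u-u_{2\delta})_\delta-(u-u_\delta)_{2\delta}$, it follows that $|\nabla u_\delta-\nabla u_{2\delta}|\le C\delta^{\gamma-1}$ where $d\ge8\delta$. Where $4\delta\le d<8\delta$, \eqref{bdry} gives $|\nabla u_\delta|\le C\delta^{\gamma-1}$. Summing over dyadic scales, we obtain $|\nabla u_\delta|\le C\delta^{\gamma-1}$ wherever $d\ge4\delta$. Together with \eqref{close} for $\delta=|x-y|$, this shows that $|u(x)-u(y)|\le C|x-y|^\gamma$ when $|x-y|\le d(x)/8$. The remaining pairs are covered by \eqref{bdry}.
\end{proof}

Now let $u$ solve \eqref{DP}, with $\varphi$ H\"older continuous. It suffices to verify \eqref{bdry} on $\Omega$.

Extend $f$ by zero to a ball $B(0,R)\supset\overline\Omega$, and solve $M[w]=f\,dx$ there with zero boundary values. Near the boundary sphere $M[w]=0$, so comparison on an annulus gives $C(|x|^2-R^2)\le w\le0$. By Lemma \ref{holder}, $w$ is H\"older continuous.

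Let $\psi$ be either $\varphi-w$ or $-\varphi$ on $\partial\Omega$, extended to a function of class $C^\alpha$ on $\R^n$ for some $0<\alpha<1$. For suitable constants $C_1,C_2$ and all $0<\delta\le1$, the function
$$b=\psi_\delta-C_1\delta^\alpha+C_2\delta^{\alpha-2}\eta$$
is admissible in $\Omega$ and is at most $\psi$ on $\partial\Omega$. Moreover,
$$b(x)\ge\psi(y)-C\delta^\alpha-C\delta^{\alpha-2}|x-y|\qquad\text{for }x\in\overline\Omega,\ y\in\partial\Omega.$$
For $\psi=\varphi-w$, comparison gives $u\ge w+b$. For $\psi=-\varphi$, the maximum principle gives $u\le-b$. Taking $\delta=|x-y|^{1/2}$ when $|x-y|\le1$ proves \eqref{bdry} with exponent $\alpha/2$.\qed

\end{document}
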